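\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\bT}{\mathbb T}
\newcommand{\bL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\tH}{\widetilde H}
\newcommand{\ot}{\otimes}
\newcommand{\wot}{\mathbin{\widehat\otimes}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
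\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spa}{Spa}

\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Frobenius pencils and the size of completed cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the characteristic varieties of the admissible mod~$p$
representations that occur in the completed cohomology of Shimura
varieties of Hodge type. A covector can occur $j$ degrees below the middle
only if every member of the pencil spanned by it and its Frobenius image
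has a Springer fiber of dimension at least~$j$. As a consequence, for every
arithmetic lattice in $\SU(a,b)$ and every unramified prime~$p$, the
cohomology with coefficients in $\F_p$ grows along the $p$-adic congruence
tower at most with the exponent conjectured to be optimal for the Betti
numbers. For $\SU(n-1,1)$, this exponent is $ni$ in every degree $i<n-1$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\medskip

\subsection{{}}
Admissible representations come in different sizes. Let $\pi$ be an
admissible smooth representation of a $p$-adic Lie group over $\F_p$, and
let $K_m$ be the $m$-th congruence subgroup. The space of $K_m$-invariants
in $\pi$ grows like $p^{me}$ for an integer $e=\dim\pi$, which lies between
zero and the dimension of the group. For the group $\Z_p$, the dual of $\pi$
is a finitely generated $\F_p[[y]]$-module, and $e$ tells whether it is
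torsion. In general, $e$ is the dimension of a cone $\Ch(\pi)$ in the dual
of the Lie algebra modulo~$p$, called the \emph{characteristic variety}.

Duality in natural characteristic is organized by size.
Kohlhaase~\cite{Koh} constructed a duality on each layer of the filtration
of the category of admissible representations by dimension.
Positselski~\cite{Pos} obtained a single involution on the derived category
of bounded complexes with admissible cohomology. Given such a complex, one
would like to know in which layers its cohomology modules lie.

\subsection{{}}
The principal examples come from arithmetic groups. Let $G$ be a semisimple
group over $\Q$ whose symmetric space is Hermitian of complex
dimension~$d$. Let $K\subset G(\Q_p)$ be a compact open subgroup and
$\Gamma\subset G(\Q)\cap K$ an arithmetic subgroup. The \emph{completed
cohomology}
$$
 \tH^i=H^i(\Gamma,\,C^\infty(K,\F_p))
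$$
is an admissible representation of $K$. When $\Gamma$ is cocompact and
torsion-free, the underlying complex is self-dual up to a shift. The numbers
$\dim\tH^i$ govern the growth of the mod~$p$ cohomology of the groups
$\Gamma_m=\Gamma\cap K_m$.

Calegari and Emerton~\cite{CE1,CE2} initiated the study of these numbers.
They conjectured that $\tH^i=0$ for $i>d$, and that $\tH^i$ has codimension
greater than $d-i$ for $i<d$. The vanishing is now known for Shimura
varieties~\cite{Sch3,HJ,RC2,He}, and duality converts it into the bound
$d-i$ for the codimension. For a lattice in $\SU(n-1,1)$ defined over $\Q$,
even the conjectured bound allows $\tH^1$ to have dimension $n^2-n$.

\subsection{{}}
Much stronger statements are expected for the Betti numbers. Sarnak and
Xue~\cite{SX} predicted bounds in terms of the decay of matrix
coefficients. Marshall~\cite{Mar1} found the exact exponent for
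$\mathrm U(2,1)$. Marshall and Shin~\cite{MS} obtained the exponent $ni$ in
degree $i$ for $\mathrm U(n-1,1)$ at split levels. Dalal and
Gerbelli-Gauthier~\cite{DGG} treated general signatures and conjectured a
formula for the optimal exponent. These results rest on the endoscopic
classification of automorphic representations, which gives no information
about torsion classes.

We prove that, in the $p$-adic tower, the conjectured exponent bounds the
whole cohomology modulo~$p$.

\subsection{{}} \label{exponent-introd}
Let $F$ be a totally real field of degree $f$, and let $G$ be the
restriction of scalars of a simply connected $F$-group, with
$$
 G(\R)\simeq\SU(a,b)\times\SU(n)^{f-1},\qquad a+b=n,\quad a,b\ge1.
$$
Up to commensurability, every arithmetic lattice in $\SU(a,b)$ comes from
such a group. For a partition $\kappa=(k_s)$ of $n$ having $T_e$ parts equal
to $e$, put
\begin{equation} \label{R-kappa}
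 R(\kappa)=\frac12\Bigl(n^2-\sum\nolimits_s k_s^2\Bigr)
 +\frac12\sum\nolimits_e T_e(T_e+1).
\end{equation}
Let $R_i$ be the maximum of $R(\kappa)$ over the partitions with parts
$k_s=a_s+b_s$, where $a_s,b_s\ge0$ and
\begin{equation} \label{VZ}
 \sum a_s=a,\qquad\sum b_s=b,\qquad ab-\sum a_sb_s\le i.
\end{equation}
These are the data indexing the cohomological representations that
contribute in degrees at most $i$ \cite{VZ}. The number $R(\kappa)$ is the
exponent $R_0$ of~\cite[Section~1.2]{DGG}.\footnote{In the formula displayed
there, $T_i^2d_i$ should be read as $T_i^2d_i^2$, as one sees from the case
of the trivial representation.}

Our main result, Theorem~\ref{growth-thm}, says that for every prime $p$ at
which $G$ is unramified
$$
 \dim\tH^i\le f(R_i-1)\qquad\text{and}\qquad
 \dim H^i(\Gamma_m,\F_p)\ll p^{mf(R_i-1)}.
$$
Subtracting $1$ accounts for the passage from $\mathrm U$ to $\SU$. The
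lattice need not be cocompact, and it need not be a congruence subgroup. For
$b=1$ the bound reads
$$
 \dim H^i(\Gamma_m,\F_p)\ll p^{mfni},\qquad 0\le i<n-1.
$$
This cannot be improved in the cases where matching lower bounds for the
Betti numbers are known~\cite{Mar1,DGG}.

\subsection{{}}
These estimates follow from a statement about all Shimura varieties of Hodge
type. Let $k=\overline\F_p$, let $\g_k^*$ be the dual of the Lie algebra
over $k$, and let $\phi$ be its Frobenius map. A point $x$ of the
Hodge--Tate flag variety over $k$ is a parabolic subgroup, with a nilradical
$\n_x$. The \emph{Springer fiber} of a covector $\lambda$ is the variety
$\cB(\lambda)$ of all $x$ such that $\lambda(\n_x)=0$.
Theorem~\ref{support-thm} says that
\begin{equation} \label{support-introd}
 \xi\in\Ch(\tH^i)\quad\Longrightarrow\quad
 \dim\cB(\xi+z\,\phi\xi)\ge d-i\ \text{ for all } z\in k.
\end{equation}
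We call $\xi+z\,\phi\xi$ the \emph{Frobenius pencil} of $\xi$.

The whole pencil is needed. Take $G(\R)=\SU(n-1,1)$ with $n\ge4$, a split
prime $p$, and $i=1$. The condition at $z=0$ says that, modulo scalars,
$\xi$ is a matrix $u\ot w$ of rank at most one. Such matrices form a variety
of dimension $2n-1$. The other values of $z$ force one of the lines spanned
by $u$ and $w$ to be defined over $\F_p$, and the dimension drops to~$n$.

\subsection{{}}
The proof of~\eqref{support-introd} follows the pattern of the generic
vanishing theorem of Green and Lazarsfeld~\cite{GL}; a mod~$p$ version for
abelian varieties is in~\cite{BSS}. A covector $\xi$ is tested by a
character of $K_m$ with values modulo~$p$. Geometric Sen theory, due to
Pan~\cite{Pan1} and Rodr\'\i guez Camargo~\cite{RC1,RC2}, describes the
Higgs field of the resulting line bundle. The cohomology should be
concentrated along the zeros of this field, that is, over a Springer fiber.

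The difficulty is that Sen theory loses a bounded power of $p$, which is
fatal for $\F_p$-coefficients. We overcome it by using characters far from
the identity and raising approximate sections to large $p$-power exponents
(Proposition~\ref{acyclic-prop}). The pencil appears because, at suitable
radii, the series $\log(1+\varpi y)$ has two leading terms. To count the
pencils, we adapt the isotropy argument for Laumon's global nilpotent
cone~\cite{Lau} to an inseparable situation.

\subsection{{}}
We do not treat the primes at which $G$ is ramified. We compute the
dimension of the locus in~\eqref{support-introd} only for the groups of
Section~\ref{exponent-introd}. We prove no lower bounds, so for general
signatures the optimality of the exponent remains the conjecture
of~\cite{DGG}.

\Section{Characteristic Varieties}

\subsection{Congruence subgroups}
Let $C=\mathbb C_p$, with the valuation $v$ normalized by $v(p)=1$, the
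maximal ideal $\m_C$, and the residue field $k$. We write $p^\epsilon$ for
any element of valuation $\epsilon$. A module is \emph{almost zero} if it is
killed by $\m_C$.

Let $\cG$ be a semisimple group scheme over $\Z_p$, and let
$e_1,\dotsc,e_N$ be a basis of its Lie algebra $\g$. For $m\ge2$, the kernel
$K_m$ of $\cG(\Z_p)\to\cG(\Z/p^m)$ is a uniform pro-$p$-group, and
$K_m^p=K_{m+1}$. There is a surjective homomorphism
$$
 \ell_m\colon K_m\longrightarrow\g/p^m\g,\qquad g\longmapsto(g-1)/p^m,
$$
with the kernel $K_{2m}$. Put $K=K_2$, $\Lambda_m=\F_p[[K_m]]$, and
$\Lambda=\Lambda_2$. Choose $g_i\in K_m$ with $\ell_m(g_i)=e_i$. The graded
ring of $\Lambda_m$ for the powers of its maximal ideal $\m$ is the
polynomial ring $\F_p[y]=\F_p[y_1,\dotsc,y_N]$ in the symbols of the
elements $g_i-1$ \cite[Theorem~7.24]{DSMS}. Its $k$-points form the space
$\g_k^*=\Hom(\g,k)$, and $\phi$ raises the coordinates to the $p$-th power.

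For a finitely generated $\Lambda_m$-module $M$, the characteristic variety
$\Ch(M)\subset\g_k^*$ is the support of $\gr M$ for any good filtration. It
is a closed $\phi$-stable cone. The characteristic variety of an extension
is the union of those of its terms. Restriction to $\Lambda_{m+1}$ does not
change $\Ch(M)$. Indeed, the submodules $\m^{pj}M$ form a good filtration
over $\Lambda_{m+1}$, whose generators act on $\gr M$ by $y_i^p$; so the
new variety is $\phi(\Ch(M))=\Ch(M)$. We pass between left and right modules
by inversion in the group, which acts on $\g_k^*$ by $-1$.

For an admissible representation $\pi$ of $K$ over $\F_p$, put
$\Ch(\pi)=\Ch(\pi^\vee)$ and $\dim\pi=\dim\Ch(\pi)$. The following estimate
is standard.

\begin{lem} \label{growth-lem}
For every admissible $\pi$ and every $j$, one has
$\dim H^j(K_m,\pi)\ll p^{m\dim\pi}$ as $m\to\infty$.
\end{lem}

\begin{proof}
Put $M=\pi^\vee$, $e=\dim\pi$, and $Q=p^{m-2}$. The dual of $H^j(K_m,\pi)$
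is $\Tor_j^\Lambda(\F_p[K/K_m],M)$, and
$\gr\F_p[K/K_m]=\F_p[y]/(y_1^Q,\dotsc,y_N^Q)$. Using a filtered free
resolution of $M$, we bound its dimension by that of the Koszul homology of
$y_1^Q,\dotsc,y_N^Q$ on $\gr M$. The ideal $(y_i^Q)$ is invariant under
linear changes of coordinates over $k$. So we may assume that
$y_1,\dotsc,y_e$ is a system of parameters for $k\ot\gr M$. The Koszul
complex of $y_1^Q,\dotsc,y_e^Q$ is an iterated extension of $Q^e$ copies of
the Koszul complex of $y_1,\dotsc,y_e$, whose homology is
finite-dimensional. Each further variable at most doubles the total
dimension of the homology.
\end{proof}

\subsection{The tautological character} \label{character-subsecn}
Fix $z\in k^\times$ and an even integer $m\ge4$. Put $q=p^{m/2}$ and
$\nu=q(p-1)$. If $v(\varpi)=1/\nu$, then the terms of degrees $q$ and $pq$
in $\log(1+\varpi y)$ have the same valuation, and all the other terms have
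greater valuation. The ratio of these two coefficients is $\pm\varpi^\nu/p$.
We choose $\varpi\in\cO_C$ so that this ratio reduces to $z$, and denote the
ratio also by $z$. Consider the character of the additive group $\g$
$$
 \chi\colon\g\longrightarrow\cO_C\langle y\rangle^\times,\qquad
 \chi(e_i)=1+\varpi y_i,
$$
and the linear map $\lambda\colon\g\to\cO_C[y]$ given by
$\lambda(e_i)=y_i^q+zy_i^{pq}$. There is $\beta\in C$ with
\begin{equation} \label{log-chi}
 \beta^{-1}\log\chi\equiv\lambda\pmod{\m_C},\qquad
 v(\beta)=\frac1{p-1}-\frac m2.
\end{equation}
The value of $\lambda$ at a point $\xi\in\g_k^*$ is the covector
\begin{equation} \label{lambda-xi}
 \lambda_\xi=\phi^{m/2}\xi+z\,\phi^{m/2+1}\xi.
\end{equation}

Modulo $p$, the character $\chi$ factors through $\g/p^m\g$. Denote by $L$
the ring $(\cO_C/p)[y]$ on which $K_m$ acts through $\chi\circ\ell_m$. A
subscript $\xi$ will mean the localization of an $L$-module at the maximal
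ideal defined by $\xi$.

\begin{lem} \label{rees-lem}
Let $P$ be a bounded complex of finitely generated free right
$\Lambda_m$-modules. If $H^j(P\ot_{\Lambda_m}L)_\xi$ is killed by
$p^\epsilon$ for some $\epsilon<1$, then $\xi\notin\Ch(H^j(P))$.
\end{lem}

\begin{proof}
Let $\widetilde\Lambda=\bigoplus_{r\in\Z}\m^rt^{-r}$ be the Rees ring of
$\Lambda_m$, where $\m^r=\Lambda_m$ for $r\le0$. Put $y_i=(g_i-1)t^{-1}$. The
element $t$ is a central nonzerodivisor, and $\widetilde\Lambda/t=\F_p[y]$.
Commutators in $K_m$ lie in $K_{2m}\subset1+\m^{p^m}$. So the $y_i$ commute
modulo $t^{p^m-2}$, and hence modulo $t^\nu$. Therefore
$\widetilde\Lambda/t^\nu=\F_p[t,y]/t^\nu$, with $g_i$ mapping to $1+ty_i$.
The flat base change $\F_p[t]/t^\nu\to\cO_C/p$, $t\mapsto\varpi$, turns this
ring into $L$.

The graded $\widetilde\Lambda$-module $H^j(P\ot\widetilde\Lambda)$ is
finitely generated, and it becomes $H^j(P)[t^{\pm1}]$ when $t$ is inverted.
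Its quotient $\widetilde M$ by the $t$-torsion is the Rees module of a good
filtration on $H^j(P)$. Moreover, $\widetilde M/t^\nu$ is a subquotient of
$H^j(P\ot\widetilde\Lambda/t^\nu)$. Thus the module
$$
 M'=\bigl(\widetilde M/t^\nu\ot_{\F_p[t]}\cO_C/p\bigr)_\xi
$$
is killed by $p^\epsilon$. It is also flat over $\cO_C/p$, so
$M'=p^{1-\epsilon}M'$, and $M'=0$. Reducing modulo $\m_C$, we see that $\xi$
is not in the support of $\widetilde M/t$.
\end{proof}

\Section{Acyclicity on a Disc}

\subsection{Abelian torsors on the torus}
In this section we work over any complete algebraically closed extension
$C'$ of $C$. Let $\bB$ be the closed unit disc with the coordinate $s$, and
let $\bT\subset\bB$ be the torus on which $T=1+s$ is a unit. Let $\bT_\infty$
be its perfectoid cover, obtained by extracting the $p$-power roots of $T$.
Put
$$
 B_0=\cO_{C'}\langle T^{\pm1}\rangle,\qquad
 B=\cO^+(\bT_\infty)=\widehat\bigoplus_{r\in\Z[1/p]\cap[0,1)}B_0T^r.
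$$
A generator $\gamma$ of the Galois group $\Z_p$ multiplies $T^r$ by a
$p$-power root of unity, which is nontrivial for $r\ne0$. On the sum of the
terms with $r\ne0$, the operator $\gamma-1$ is invertible after inverting
$p$, and its inverse has norm at most $|p|^{-1}$.

We use almost purity in the following form~\cite[Section~4]{Sch1}. If
$Y\to\bT_\infty$ is a torsor under a profinite group $\Delta$, then $Y$ is
affinoid perfectoid, and the map $B/p^r\to R\Gamma(\Delta,\cO^+(Y)/p^r)$ is
an almost isomorphism for all $r>0$. The same holds without reduction
modulo~$p^r$.

Let $\cT\to\bT$ be a torsor under the additive group $\g$, and put
$\widetilde B=\cO^+(\cT\times_\bT\bT_\infty)$. By almost purity, there is an
element $\psi\in p^{-1}\g\ot\widetilde B$ with $u(\psi)=\psi-u$ for all
$u\in\g$. Correcting it by an element of $p^{-2}\g\ot B$, we arrange that
\begin{equation} \label{psi}
 u(\psi)=\psi-u,\qquad\gamma(\psi)=\psi+\theta,\qquad
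 \psi\in p^{-2}\g\ot\widetilde B,\quad\theta\in p^{-1}\g\ot B_0.
\end{equation}
The element $\theta=\theta_\cT$ depends only on $\cT$.

\subsection{Line bundles with a large Higgs field}
Let $D\in\cO_{C'}[y]$ be a polynomial with nonzero reduction, and put
$A=\cO_{C'}\langle y,1/D\rangle$. The torsor $\cT$ and the character $\chi$
define a local system $\cL$ of $A/p$-modules on $\bT$. Put
$$
 h=\langle\log\chi,\theta_\cT\rangle\in(A\wot B_0)[1/p].
$$
Tensor products of local systems with $\cO^+/p$ are always taken over the
ring of constants, here $\cO_{C'}/p$.

\begin{prop} \label{acyclic-prop}
Suppose that $h$ is the product of a unit of $A\wot B_0$ and a scalar of
valuation at most $-i$, where $i\ge1$ is an integer. Then
$H^*(\bT,\cL\ot\cO^+/p)$ is killed by $p^\epsilon$ for every
$\epsilon>p^{-i}$.
\end{prop}

\begin{proof}
Put $\cR=A\wot B$ and $\widetilde\cR=A\wot\widetilde B$. The reduction of
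$\cR$ modulo the maximal ideal of $\cO_{C'}$ is a domain. So $\cR$ is a
domain with a multiplicative norm. By almost purity,
$\widetilde\cR^{\,\g}=\cR$.

Since $\chi\equiv1$ modulo $\varpi$, the higher $\g$-cohomology of
$\widetilde\cR$ twisted by $\chi$ is almost zero, by d\'evissage and
completeness. Hence $\varpi^{1/2}\in\widetilde\cR/\varpi$ lifts to a twisted
invariant. Dividing by $\varpi^{1/2}$, we get a unit $e\in\widetilde\cR$
with $u(e)=\chi(u)^{-1}e$ for all $u\in\g$. It trivializes $\cL\ot\cO^+/p$
on $\bT_\infty$. So the cohomology in question is almost isomorphic to that
of the two-term complex
$$
 \gamma-1\colon\ \cR e/p\longrightarrow\cR e/p.
$$
It suffices to show that $\gamma-1$ is invertible on $\cR e[1/p]$, and that
its inverse has norm at most $|p|^{-\epsilon_0}$, where $\epsilon_0=p^{-i}$.

Choose $j\ge i$ so large that $\chi^{p^j}\equiv1$ and
$p^j\langle\log\chi,\psi\rangle\equiv0$ modulo $p^2$. Put
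$$
 e'=\exp\bigl(p^j\langle\log\chi,\psi\rangle\bigr).
$$
By~\eqref{psi}, we have $u(e')=\chi(u)^{-p^j}e'$ and
$\gamma(e')=\exp(p^jh)e'$. In particular, $e^{p^j}=ge'$ with
$g\in\cR^\times$.

We first prove the invertibility. Approximate $g$ modulo $p^{j+2}$ by an
element $g_0$ fixed by $\gamma^{p^l}$ for some $l\ge j$. The quotient
$g/g_0$ has a $p^j$-th root in $\cR^\times$. Dividing $e$ by this root, we
may assume that $g=g_0$. Then
$(\gamma^{p^l}e/e)^{p^j}=\exp(p^{l+j}h)$. Since $\cR$ is a domain,
$\gamma^{p^l}e/e$ equals $\exp(p^lh)$ times a $p$-power root of unity.
Thus $\gamma^{p^l}-1$ acts on each summand $(A\wot B_0)T^re$ by
$\zeta\exp(p^lh)-1$ for a $p$-power root of unity $\zeta$. This is a unit
multiple of $\zeta-1$ if $\zeta\ne1$, and a unit multiple of $p^lh$ if
$\zeta=1$. So $\gamma^{p^l}-1$ is invertible on $\cR e[1/p]$, and therefore
so is $\gamma-1$.

To bound the inverse, suppose that $x\in\cR e$ has norm one and
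$\gamma x\equiv x$ modulo $p^{\epsilon_0}$. Raising to the power $p^i$ gives
a congruence modulo $p$. Each further $p$-th power gains one more factor
of~$p$. Hence
$$
 (\gamma-1)\bigl(x^{p^j}\bigr)\equiv0\pmod{p^{j-i+1}},
$$
and $x^{p^j}\in\cR e'$ has norm one. But $\gamma-1$ acts on each summand
$(A\wot B_0)T^re'$ by $\zeta\exp(p^jh)-1$. As above, this is a unit times a
scalar of valuation at most $v(p^jh)\le j-i$. This contradiction shows that
$|(\gamma-1)x|>|p|^{\epsilon_0}|x|$ for all nonzero $x$.
\end{proof}

\subsection{The Sen operator}
A $K$-torsor $\widetilde X$ over a smooth rigid space $X$ has a
\emph{geometric Sen operator} $\Theta$ \cite[Theorem~3.3.4]{RC1}. It assigns
to a vector field $\partial$ on $X$ an equivariant section $\Theta(\partial)$
of $\g\ot\widehat\cO$ on $\widetilde X$; we trivialize the Tate twist. It is
compatible with pullbacks, with extensions of the base field, and with
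reductions of the structure group.

For a $K_m$-torsor $\widetilde\bT\to\bT$ with $m$ large, it has the following
description. Fix a closed embedding $\cG\subset\mathrm{GL}(V)$. By almost
purity and Faltings' descent for small representations (\cite[Lemma~1]{Fal},
\cite[Section~II.14]{AGT}), there are an absolute constant $c_1$, a matrix
$\Phi$ over $\cO^+(\widetilde\bT\times_\bT\bT_\infty)$, and a matrix
$\vartheta$ over $B_0$ such that
\begin{equation} \label{faltings}
 \Phi-1\equiv\vartheta\equiv0\pmod{p^{m-c_1}},\qquad
 g(\Phi)=g^{-1}\Phi,\qquad\gamma(\Phi)=\Phi\exp\vartheta
\end{equation}
for all $g\in K_m$. Then
$\Theta(T\partial_T)=\pm\Phi\vartheta\Phi^{-1}$, the sign being a matter of
convention.

\begin{lem} \label{sen-lem}
Let $\cT\to\bT$ be a $\g$-torsor whose reduction modulo $p^m$ is the
pushout of $\widetilde\bT$ by $\ell_m$. Then
$\theta_\cT\equiv\pm p^{-m}\Theta(T\partial_T)$ modulo $p^{m-c_2}$, where
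$c_2$ is an absolute constant.
\end{lem}

\begin{proof}
All congruences in this proof are modulo $p^{m-c}$ for suitable absolute
constants $c$. Put $\Psi=p^{-m}(\Phi-1)$. By~\eqref{faltings}, we have
$g(\Psi)\equiv\Psi-\ell_m(g)$ and $\gamma(\Psi)\equiv\Psi+p^{-m}\vartheta$.
Consider the fiber product of $\widetilde\bT$ and $\cT$ over their common
quotient, pulled back to $\bT_\infty$. On it, $\Psi-\psi$ is congruent to
all its conjugates over $\bT_\infty$. By almost purity, it is congruent to a
matrix $\Psi_0$ over $B[1/p]$. Hence
$p^{-m}\vartheta-\theta_\cT\equiv(\gamma-1)\Psi_0$. Projecting to the
summand $B_0[1/p]$ gives $p^{-m}\vartheta\equiv\theta_\cT$. Finally,
$p^{-m}\Phi\vartheta\Phi^{-1}\equiv p^{-m}\vartheta$.
\end{proof}

\subsection{Small discs}
The Picard group of $\bB$ is trivial. So a $\Z/p^m$-torsor on $\bB$ is
obtained by extracting the $p^m$-th root of a unit $1+g(s)$, where $g(0)=0$
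and $|g|<1$. Consequently, it lifts to a $\Z_p$-torsor on $\bB$. It also
splits on the disc $|s|\le|p|^{m+2}$, where the binomial series converges.

\begin{lem} \label{split-lem}
Let $m=2^r$ with $r\ge1$. For every $K$-torsor on $\bB$, the associated
$K/K_m$-torsor splits on the disc $|s|\le|p|^{m+2r}$.
\end{lem}

\begin{proof}
There is nothing to prove for $r=1$. Suppose that the assertion holds
for~$r$. On the disc in question, the torsor reduces to $K_m$. The group
$K_m/K_{2m}$ is abelian of exponent $p^m$. So the torsor splits modulo
$K_{2m}$ after the radius is multiplied by $|p|^{m+2}$.
\end{proof}

For $m=2^r$, consider the map
$$
 \rho_m\colon\bT\longrightarrow\bB,\qquad T\longmapsto p^{m+2r}(T-1).
$$
Given a $K$-torsor, we denote by $\bL$ the local system attached to the
induced representation $\Lambda\ot_{\Lambda_m}L$.

\begin{prop} \label{disc-prop}
Let $\epsilon>0$, and let $c\ge0$ be an integer. The following holds for all
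sufficiently large powers of two $m$, the bound depending only on $\epsilon$
and $c$. Suppose that a $K$-torsor on $\bB$, over any field $C'$, satisfies
$$
 \Theta(\partial_s)\equiv p^cX\pmod{p^{c+1}}
$$
for a constant $X\in\g\ot\cO_{C'}$. Put $D=\lambda(X)\in\cO_{C'}[y]$. Then
$H^*(\bT,\rho_m^*\bL\ot\cO^+/p)[1/D]$ is killed by $p^\epsilon$.
\end{prop}

\begin{proof}
If $D$ reduces to zero, then it is nilpotent modulo $p$ and the localization
vanishes. Otherwise, form the ring $A$ as above. By Lemma~\ref{split-lem},
the torsor is a disjoint union of $K_m$-torsors over the disc
$|s|\le|p|^{m+2r}$. Accordingly, $\bL$ is a direct sum there. For each
summand, lift the pushout by $\ell_m$ to a $\g$-torsor $\cT$ on this disc,
and pull it back by $\rho_m$. After extension of constants to $\cO_{C'}/p$
and inversion of $D$, the summand becomes the local system $\cL$ of
Proposition~\ref{acyclic-prop}.

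The map $\rho_m$ takes $T\partial_T$ to $p^{m+2r}T\partial_s$. Once
$m-c_2\ge2r+c+1$, Lemma~\ref{sen-lem} gives
$$
 \theta_\cT\equiv\pm p^{2r+c}\,TX\pmod{p^{2r+c+1}}.
$$
By~\eqref{log-chi}, the element $h$ is $\beta p^{2r+c}$ times an element of
$A\wot B_0$ with the same reduction as $\pm TD$. This element is a unit. The
valuation of $\beta p^{2r+c}$ is $1/(p-1)-m/2+2\log_2m+c$, which tends to
$-\infty$. It remains to apply Proposition~\ref{acyclic-prop}.
\end{proof}

The same conclusion holds over a base $\Spa(C',C'^+)$ of higher rank.
Indeed, replacing $C'^+$ by $\cO_{C'}$ does not change finite \'etale
covers, and it changes the rings $\cO^+$ of their perfectoid limits by almost
isomorphisms.

\Section{The Support Theorem}

\subsection{Arithmetic quotients}
Let $(G',\cX)$ be a Shimura datum of Hodge type, of dimension $d$. Let $G$
be the derived group of $G'$. Assume that $G$ is unramified at $p$, and let
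$\cG$ be a reductive model of $G_{\Q_p}$. Let $\Gamma\subset G(\Q)\cap K$ be
an arithmetic subgroup, and put $\tH^i=H^i(\Gamma,C^\infty(K,\F_p))$.

Fix an isomorphism $\iota\colon\mathbb C\simeq C$. It determines the type of
the Hodge--Tate parabolic subgroups of $\cG_{\cO_C}$. Let $\cF$ be the
smooth projective $\cO_C$-scheme of parabolic subgroups of this type, and
let $\n\subset\g\ot\cO_\cF$ be the bundle of their nilradicals. For
$\eta\in\g_k^*$, put
$$
 \cB(\eta)=\{x\in\cF_k\mid\eta(\n_x)=0\}.
$$

Until the proof of Theorem~\ref{support-thm}, we assume that $\Gamma$ is
\emph{small}. This means that it preserves a component $\cX^+$ of $\cX$ and
lies in a neat level subgroup $K'^pK'_p$ of $G'$, with $K\subset K'_p$ and
$K'^p$ as small as the results quoted below require. Then
$S=\Gamma\backslash\cX^+$ is finite \'etale over a Shimura variety, and
$S_m=\Gamma\backslash(\cX^+\times K/K_m)$ is a $K/K_m$-torsor over $S$.

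Denote by $S_m^*$ and $\bar S_m$ the normalizations in $S_m$ of the minimal
compactification and of a smooth projective toroidal compactification. We
view them as adic spaces over $C$ by means of $\iota$. Put
$\bar S=\bar S_2$. By Abhyankar's lemma, $\bar S_\infty=\varprojlim\bar S_m$
is a pro-Kummer-\'etale $K$-torsor over $\bar S$. We refer to~\cite{DLLZ}
for the Kummer \'etale topology. A reader interested only in cocompact
lattices can ignore the boundary throughout.

\subsection{The period map}
There is a $K$-equivariant Hodge--Tate period map $\HT$ from $\bar S_\infty$
to the generic fiber of $\cF$. We need two facts about it, both obtained by
pullback from the Shimura variety.

\smallskip
(HT1) The scheme $\cF$ has a finite cover by affine open subsets $U$ with
the following property. For large $m$, the preimage under $\HT$ of the
adic generic fiber of the formal completion of $U$ is the preimage of an
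affinoid $W_m^*\subset S_m^*$. Moreover, for every $g\in\cO(U)$, the function
$g\circ\HT$ is congruent modulo $p$ to an element of $\cO^+(W_m^*)$.

\smallskip
(HT2) On $\bar S_\infty$, the Sen operator is an isomorphism from
$T_{\bar S}(-\log)\ot\widehat\cO$ onto
$\HT^*\n\subset\g\ot\widehat\cO$.

\smallskip
The second fact is~\cite[Theorem~1.1.4]{RC2}. The first one
is~\cite[Theorem~IV.1.1]{Sch3} together with~\cite[Theorem~2.1.3]{CS};
see~\cite[Section~4.4]{BP} for the compatibility with toroidal
compactifications. The sets $U$ are the preimages of the standard affine
charts of a Lagrangian Grassmannian. To define them over $\cO_C$, replace
the symplectic representation of $G'$ by the sum of eight copies of it. This
sum contains a $\cG$-stable self-dual lattice, by Zarhin's trick. The
resulting map from $\cF$ pulls the Pl\"ucker bundle back to a bundle that is
ample on the generic fiber, hence on the special fiber as well. So the
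preimages of the charts are affine. One value of $m$ serves for all $g$,
since $\cO(U)/p$ is finitely generated over $\cO_C/p$.

\subsection{Sheaves on the flag variety}
Fix $z\in k^\times$, let $m$ be a large power of two, and let $\bL$ be the
local system on $S$ attached to $\Lambda\ot_{\Lambda_m}L$. Writing $\jmath$
for the inclusion of the complement of the boundary, put
$$
 \cM=\jmath_!\bL\ot\cO^+/p.
$$
For a sheaf extended by zero, the \'etale and the Kummer \'etale cohomology
agree. The group $K$ acts trivially on $\cF$ modulo $p$. So $\HT$ induces a
morphism of ringed sites $\bar\pi$ from $(\bar S,\cO^+/p)$ to the scheme
$\cF_{\cO_C/p}$. Put
$$
 \cE^i=\m_C\ot_{\cO_C}R^i\bar\pi_*\cM.
$$

\begin{lem} \label{sheaves-lem}
\textup{(a)} The map $H^j_c(S,\bL)\to H^j(\bar S,\cM)$ is an almost
isomorphism for all $j$. \par
\textup{(b)} For large $m$, the sheaves $\cE^i$ are quasi-coherent, and they
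vanish for $i>d$. For $U$ as in \textup{(HT1)}, one has
$\cE^i(U)=\m_C\ot H^i(\bar\pi^{-1}U,\cM)$.
\end{lem}

\begin{proof}
The sheaf $\bL$ is the direct image of the local system on $S_m$ attached
to~$L$. The latter has a finite filtration by the powers of $\varpi$, with
constant quotients $(\cO_C/\varpi)[y]$. Our spaces are quasi-compact and
quasi-separated, so cohomology commutes with direct sums. Thus it suffices
to treat $\jmath_!\F_p\ot\cO^+/\varpi$ on $\bar S_m$. By derived base change,
it suffices to treat $\jmath_!\F_p\ot\cO^+/p$. Part~(a) is then the primitive
comparison theorem~\cite[Theorem~3.13]{Sch2}.

For part~(b), the derived direct image of this sheaf under
$\bar S_m\to S_m^*$ is again $\jmath_!\F_p\ot\cO^+/p$, since its stalks on
the boundary vanish. We now use Zavyalov's theorem on $p$-adic nearby
cycles~\cite[Section~6]{Zav}. It says that, for a Zariski-constructible
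$\F_p$-sheaf $\mathcal K$ on an affinoid $W$ of dimension at most $d$, the
modules $H^i(W,\mathcal K\ot\cO^+/p)$ are almost zero for $i>d$. It also says
that their localizations at $g\in\cO^+(W)$ compute the cohomology of the
subset $|g|=1$. Apply it to $W_m^*$. By (HT1), the preimages of the
principal open subsets of $U$ are subsets of this form.
\end{proof}

The $\cE^i$ are also modules over $(\cO_C/p)[y]$. We view them as
quasi-coherent sheaves on $\cF_{\cO_C/p}\times\mathbb A^N$. The underlying
space of this scheme is that of $\cF_k\times\g_k^*$. Let $Y$ be its closed
subset defined by the condition $\lambda_\xi(\n_x)=0$.

\begin{prop} \label{off-springer-prop}
Let $\epsilon>0$. For all sufficiently large powers of two $m$, the sheaves
$p^\epsilon\cE^i$ vanish outside $Y$.
\end{prop}

\begin{proof}
Let $U$ be as in (HT1), and choose finitely many sections generating
$\n(U)$. Over $U$, the complement of $Y$ is the union of the sets
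$\lambda(X)\ne0$, where $X$ runs over these sections. Fix one such $X$ and
put $W=\bar\pi^{-1}U\subset\bar S$. We have to show that
$H^i(W,\cM)[1/\lambda(X)]$ is killed by $p^\epsilon$ for $i\le d$.

By (HT2), the section $X\circ\HT$ is the image under $\Theta$ of a
logarithmic vector field with coefficients in $\widehat\cO$. Modulo any power
of $p$, these coefficients come from a finite level of the tower. There they
lift to functions, locally in the Kummer \'etale topology. So $W$ has a finite
Kummer \'etale cover by affinoids $W'$, each carrying a logarithmic vector
field $\partial$ and a section $X'\in\g\ot\cO^+(W')$ such that
\begin{equation} \label{theta-X}
 \Theta(\partial)\equiv X'\equiv X\circ\HT\pmod p.
\end{equation}
These congruences hold on the whole $K$-torsor over $W'$, because $K$ acts
trivially on $\g/p$. The fiber products of the $W'$ over $W$ are affinoids
with the same data. None of this depends on $m$. By the \v Cech spectral
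sequence, it suffices to prove our assertion, with a smaller $\epsilon$, for
each of finitely many such affinoids. We denote one of them again by $W'$,
and put $D=\lambda(X')$.

The derivation $\partial$ of $\cO(W')$ is bounded. Choose $c\ge0$ with
$p^c\partial(\cO^+(W'))\subset p^2\cO^+(W')$. The ring homomorphism
$\exp(sp^c\partial)$ defines a flow
$$
 \mu\colon W'\times\bB\longrightarrow W',
$$
which agrees with the projection at $s=0$, and also on $\cO^+(W')$
modulo~$p$. Since $\partial$ is logarithmic, the flow preserves the boundary
and its complement. Let $\mu_m\colon W'\times\bT\to W'$ be the composition of
$\mu$ with $1\times\rho_m$. It has the section $T=1$. So
$H^i(W',\cM)[1/D]$ is a direct summand of
$$
 H^i(W'\times\bT,\ \mu_m^*\jmath_!\bL\ot\cO^+/p)[1/D].
$$
Here $D$ has the same pullback modulo $p$ under $\mu_m$ and under the
projection.

We compute this module by the Leray spectral sequence of the projection to
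$W'$. The stalks of the higher direct images at a geometric point
$w\colon\Spa(C',C'^+)\to W'$ are the cohomology modules of the fiber
\cite[Proposition~2.6.1]{Hub}. They vanish if $w$ lies on the boundary.
Otherwise, pull back the $K$-torsor along the flow line $\mu_w\colon\bB\to
W'$. This map takes $\partial_s$ to $p^c\partial$. By~\eqref{theta-X}, the
Sen operator on the flow line satisfies
$$
 \Theta(\partial_s)\equiv p^cX'(w)\pmod{p^{c+1}}.
$$
Proposition~\ref{disc-prop} shows that, for any given $\epsilon'>0$ and $m$
large independently of $w$, the localized stalks are killed by
$p^{\epsilon'}$. So the localized cohomology in degree $i$ is killed by
$p^{(i+1)\epsilon'}$. It remains to take $\epsilon'$ small.
\end{proof}

\subsection{The characteristic variety of completed cohomology}
We now drop the assumption that $\Gamma$ is small.

\begin{thm} \label{support-thm}
Let $\xi\in\Ch(\tH^i)$. Then for every $z\in k$ and every choice of the
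isomorphism $\iota$, one has
$$
 \dim\cB(\xi+z\,\phi\xi)\ge d-i.
$$
\end{thm}

\begin{proof}
The group $\Gamma$ has a small normal subgroup $\Gamma'$ of finite index. By
the Hochschild--Serre spectral sequence, $\tH^i$ has a finite filtration by
subquotients of finite sums of the completed cohomology modules of $\Gamma'$
in degrees at most $i$. So we may assume that $\Gamma$ is small. By
semicontinuity, we may assume that $z\ne0$.

A triangulation of the Borel--Serre compactification gives a bounded complex
$P$ of finitely generated free right $\Lambda$-modules computing compactly
supported cohomology. Thus $H_c^j(S,\bL)=H^j(P\ot_{\Lambda_m}L)$. By
Poincar\'e duality, $H^{2d-i}(P)=H_i(S,\Lambda)$ is the dual of $\tH^i$.

Fix $\epsilon<1/(d+2)$, and choose $m$ as in Lemma~\ref{sheaves-lem} and
Proposition~\ref{off-springer-prop}. The point $\xi'=\phi^{-m/2}\xi$ also
belongs to $\Ch(\tH^i)$. By~\eqref{lambda-xi}, the fiber of $Y$ over $\xi'$
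is $\cB(\xi+z\,\phi\xi)$. Let $\delta$ be its dimension, with $\delta=-1$ if
it is empty.

Choose $\delta+1$ sections of an ample bundle on $\cF$ having no common zero
on this fiber. Their nonvanishing loci are affine. By properness, they cover
$Y$ over an affine neighborhood of $\xi'$. So every quasi-coherent sheaf
supported on $Y$ has no cohomology in degrees greater than $\delta$ over
this neighborhood. Multiplication by $p^\epsilon$ on $\cE^j$ factors through
$p^\epsilon\cE^j$, which is such a sheaf. Therefore $H^l(\cE^j)_{\xi'}$ is
killed by $p^\epsilon$ for $l>\delta$.

Only the sheaves $\cE^j$ with $0\le j\le d$ are nonzero. The Leray spectral
sequence for $\bar\pi$ and Lemma~\ref{sheaves-lem}(a) now show that
$H_c^l(S,\bL)_{\xi'}$ is killed by $p^{(d+2)\epsilon}$ whenever
$l>d+\delta$. If $\delta<d-i$, this applies to $l=2d-i$. Then
Lemma~\ref{rees-lem} gives $\xi'\notin\Ch(\tH^i)$, a contradiction.
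\end{proof}

Denote by $Z_i\subset\g_k^*$ the closed cone defined by the conditions of
the theorem. It increases with $i$. The smooth duals of an admissible
representation $\pi$ are dual to the modules
$\Ext^j_\Lambda(\pi^\vee,\Lambda)$ \cite{Koh}. So the next corollary says
that all but one of the smooth duals of the middle cohomology are small.

\begin{cor}
Assume that $\Gamma$ is small and cocompact. Then for all $j>0$ one has
$\Ch\bigl(\Ext^j_\Lambda((\tH^d)^\vee,\Lambda)\bigr)\subset Z_{d-1}$.
\end{cor}

\begin{proof}
Work modulo the modules whose characteristic variety lies in $Z_{d-1}$. This
class is preserved by the functors $\Ext^j_\Lambda(-,\Lambda)$. The complex
$P$ has cohomology in degrees at most $d$, by the theorem. Poincar\'e duality
identifies $P$ with $R\Hom_\Lambda(P,\Lambda)[-2d]$, which therefore has
cohomology in degrees at least $d$. So both complexes are concentrated in
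degree $d$, and the assertion follows.
\end{proof}

\Section{Frobenius Pencils}

\subsection{Shapes of matrices}
Let $\theta$ be an $n\times n$ matrix over a field. Let $f_1,f_2,\dotsc$ be
its invariant factors, ordered so that $f_{e+1}$ divides $f_e$. The
\emph{shape} of $\theta$ is the partition $\kappa=(k_s)$ transpose to
$(\deg f_e)$. It has $T_e=\deg q_e$ parts equal to $e$, where
$q_e=f_e/f_{e+1}$. The characteristic polynomial of $\theta$ is
$\prod q_e^e$, and its centralizer has dimension $\sum k_s^2$. For nilpotent
$\theta$, one has $k_s=\dim\ker\theta^s/\ker\theta^{s-1}$. In general, over
an algebraically closed field, $\kappa$ is the union of the shapes of the
nilpotent parts of $\theta$ on its generalized eigenspaces.

\begin{lem} \label{subspaces-lem}
The variety of $\theta$-invariant subspaces of dimension $a$ has dimension
at most $\max\sum a_s(k_s-a_s)$. The maximum is taken over the integers
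$0\le a_s\le k_s$ with $\sum a_s=a$.
\end{lem}

\begin{proof}
An invariant subspace is the sum of its intersections with the generalized
eigenspaces. So we may assume that $\theta$ is a nilpotent operator on a
space $V$. The invariant subspaces on which $\theta$ has shape $(a_s)$ are
isomorphic, as $k[\theta]$-modules, to a fixed module $W$. They are the
orbits of $\operatorname{Aut}(W)$ on the injective homomorphisms $W\to V$.
Hence they form a variety of dimension
$\dim\Hom(W,V)-\dim\End(W)=\sum a_sk_s-\sum a_s^2$.
\end{proof}

\subsection{Nilpotent pencils} \label{nilpotent-subsecn}
Let $\Sigma$ be a finite set, $H=\mathrm{GL}_n^\Sigma$ over $k$, and $\h$ its
Lie algebra with the trace form. Let $\phi$ be the map that raises matrix
entries to the $p$-th power, permutes the factors in a fixed way, and
applies $x\mapsto-x^t$ in some of them. It acts on $H$ similarly, with the
inverse transpose in place of $-x^t$.

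Let $Z\subset\h$ be an irreducible closed subvariety with the function field
$E$ and the generic point $\xi\in\h(E)$. Its \emph{generic pencil} is
$$
 \theta=\xi+z\,\phi\xi\in\h(E(z)),
$$
where $z$ is now an indeterminate. Denote by $\kappa_\sigma=(k_{\sigma,s})$
the shape of the component $\theta_\sigma$.

\begin{prop} \label{nilpotent-prop}
If the generic pencil of $Z$ is nilpotent, then
$$
 \dim Z\le\frac12\sum\nolimits_\sigma
 \Bigl(n^2-\sum\nolimits_s k_{\sigma,s}^2\Bigr).
$$
\end{prop}

\begin{proof}
The kernels of the powers of $\theta$ form a flag over $E(z)$. It extends to
a morphism $x\colon\mathbb P^1_E\to H/Q$, where $Q$ is a parabolic subgroup
with a nilradical $\fu$. The right-hand side of the desired inequality is
$u=\dim\fu$. We have $\theta(z)\in\fu_{x(z)}$ at all finite points, and
$\phi\xi\in\fu_{x(\infty)}$.

Write $\xi=h\xi_0h^{-1}$, with $h\in H(E)$ and $\xi_0$ in Jordan form. The
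orbits of $\xi_0$ and $\phi\xi_0$ have the same dimension, say $2w$. The
variety of triples $(x',x'',\eta)$ with $\eta\in\fu_{x'}\cap\fu_{x''}$ is a
finite union of conormal bundles in $T^*(H/Q\times H/Q)$. So it has dimension
$2u$. It follows that the variety of all $x'$ with $\phi\xi_0\in\fu_{x'}$ has
dimension at most $u-w$.

The flag $\phi(h)^{-1}x(\infty)$ is an $E$-point of the latter variety. Its
field of definition $E_1\subset E$ has transcendence degree at most $u-w$
over $k$. Let $\mathcal D$ be the $E$-vector space of derivations of $E$
vanishing on $E_1$. Since $k$ is perfect,
\begin{equation} \label{derivations}
 \dim\mathcal D\ge\dim Z-(u-w).
\end{equation}
It suffices to show that $\dim\mathcal D\le w$.

Extend the differential of $E/k$ to $E(z)$ by $dz=0$. Lift $x$ locally on
$\mathbb P^1_E$ to a map $g$ into $H$, and put
$$
 \alpha=\tr(\theta\,dg\,g^{-1}).
$$
This does not depend on the lift, because $g^{-1}\theta g\in\fu$ is
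orthogonal to the Lie algebra of $Q$. So $\alpha$ is a differential form of
$E/k$ whose coefficients are polynomials in $z$. For derivations $\partial$
and $\partial'$, put $A=\partial(g)g^{-1}$ and $A'=\partial'(g)g^{-1}$. Then
\begin{equation} \label{d-alpha}
 d\alpha(\partial,\partial')=\tr\bigl(\partial(\theta)A'
 -\partial'(\theta)A+\theta[A,A']\bigr).
\end{equation}

Let $\partial,\partial'\in\mathcal D$. Near $z=\infty$, choose the lift so
that $g(\infty)=\phi(h)g_1$ with $g_1\in H(E_1)$. Derivations kill $p$-th
powers, so $\partial$ and $\partial'$ kill $g(\infty)$. Thus $A$ and $A'$ are
$O(1/z)$. For the same reason, $\partial(\theta)=\partial(\xi)$ and
$\partial'(\theta)=\partial'(\xi)$ do not depend on $z$. Every term
in~\eqref{d-alpha} is therefore $O(1/z)$. Being a polynomial in $z$, the
expression $d\alpha(\partial,\partial')$ vanishes identically.

Now evaluate at $z=0$. Write $g(0)=hg_0$, so that $g_0^{-1}\xi_0g_0\in\fu$.
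Then
$$
 \alpha(0)=\tr(\xi_0\,h^{-1}dh)+\tr(\xi_0\,dg_0\,g_0^{-1}).
$$
The second term is zero. Indeed, take a Borel subgroup over $k$ whose
nilradical contains $\xi_0$, and write $g_0=b\dot wq$ according to the Bruhat
decomposition, with $q\in Q(E)$. Then
$dg_0\,g_0^{-1}=db\,b^{-1}+g_0(q^{-1}dq)g_0^{-1}$, and both summands are
orthogonal to $\xi_0$. Differentiating the first term, we obtain
$$
 \tr\bigl(\xi_0\,[h^{-1}\partial(h),\,h^{-1}\partial'(h)]\bigr)=0
 \qquad\text{for all }\partial,\partial'\in\mathcal D.
$$

The form $\tr(\xi_0[\cdot,\cdot])$ is alternating and nondegenerate on the
quotient of $\h(E)$ by the centralizer of $\xi_0$. This quotient has
dimension $2w$. The map $\partial\mapsto h^{-1}\partial(h)$ from $\mathcal D$
to it is injective, because
$[h^{-1}\partial(h),\xi_0]=h^{-1}\partial(\xi)h$ and the entries of $\xi$
generate $E$. Its image is isotropic. So $\dim\mathcal D\le w$,
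and~\eqref{derivations} gives $\dim Z\le u$.
\end{proof}

\subsection{Pencils of an arbitrary shape}
Recall the function $R(\kappa)$ defined in~\eqref{R-kappa}.

\begin{prop} \label{shape-prop}
If $Z\subset\h$ is an irreducible closed cone whose generic pencil has the
shapes $\kappa_\sigma$, then $\dim Z\le\sum_\sigma R(\kappa_\sigma)$.
\end{prop}

\begin{proof}
The polynomial $P_\sigma(X,z)=\det(X-\theta_\sigma)$ is monic in $X$ and has
total degree $n$. It factors as $\prod_e q_{\sigma,e}^e$ over $E(z)$. By
Gauss's lemma, the monic factor $q_{\sigma,e}$ lies in $E[X,z]$. Its total
degree equals its degree $T_{\sigma,e}$ in $X$, since total degrees add.

Let $E_0\subset E$ be generated over $k$ by the coefficients of the monomials
of total degree less than $T_{\sigma,e}$ in all the $q_{\sigma,e}$. The
number of these coefficients is
$$
 t=\frac12\sum\nolimits_{\sigma,e}T_{\sigma,e}(T_{\sigma,e}+1).
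$$
Setting $z=0$ shows that $E_0$ contains the coefficients of the
characteristic polynomials of all the $\xi_\sigma$. Hence it contains those
of all the $(\phi\xi)_\sigma$. The homogeneous part of top degree in
$P_\sigma$ is $\det(X-z(\phi\xi)_\sigma)$, and the corresponding parts of the
$q_{\sigma,e}$ are its monic factors. So the remaining coefficients of the
$q_{\sigma,e}$ are algebraic over $E_0$.

Thus the map sending a point of $Z$ to the coefficients of all the
$P_\sigma$ has an image of dimension at most $t$. Its fiber through $0\in Z$
has an irreducible component $Z'$ with $\dim Z'\ge\dim Z-t$. The generic
pencil of $Z'$ is nilpotent. By semicontinuity, the centralizer of its
component with the index $\sigma$ has dimension at least
$\sum_s k_{\sigma,s}^2$. It remains to apply
Proposition~\ref{nilpotent-prop} to $Z'$.
\end{proof}

\Section{Lattices in Unitary Groups}

\subsection{The growth exponent}
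Let $F$ be a totally real field of degree $f$. Let $G$ be the restriction of
scalars to $\Q$ of a simply connected $F$-group, with
$G(\R)\simeq\SU(a,b)\times\SU(n)^{f-1}$, where $a+b=n$ and $a,b\ge1$. Let $p$
be a prime at which $G$ is unramified, and let $\cG$ be a reductive model
over $\Z_p$. For an arithmetic subgroup $\Gamma\subset G(\Q)$, put
$\Gamma_m=\Gamma\cap K_m$, and let $\tH^i$ be the completed cohomology of
$\Gamma_2$. The numbers $R_i$ are defined by~\eqref{R-kappa} and~\eqref{VZ}.

\begin{thm} \label{growth-thm}
For every arithmetic subgroup $\Gamma\subset G(\Q)$ and every $i\ge0$, one
has $\dim\tH^i\le f(R_i-1)$. Moreover, there is a constant $c$ such that
$$
 \dim_{\F_p}H^i(\Gamma_m,\F_p)\le c\,p^{mf(R_i-1)}
 \qquad\text{for all } m\ge2.
$$
\end{thm}

\begin{proof}
The group $G$ is the derived group of a Shimura datum of Hodge type
\cite[2.3.10]{Del}, of dimension $d=ab$. Put $\Sigma=\Hom(F,C)$. Then
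$\cG_k\simeq\mathrm{SL}_n^\Sigma$, and the trace form identifies $\g_k^*$
with the quotient of $\h$ by its center. By Lang's theorem, this
identification can be chosen so that the Frobenius map has the form
described in Section~\ref{nilpotent-subsecn}.

For each $\sigma\in\Sigma$, there is an isomorphism $\iota$ that takes the
noncompact real place of $F$ to $\sigma$. For this $\iota$, the variety
$\cF_k$ is the Grassmannian of $a$-planes or of $b$-planes for the factor
$\sigma$. The fiber $\cB(\theta)$ consists of the planes invariant under
$\theta_\sigma$.

Let $Z$ be an irreducible component of the preimage of $\Ch(\tH^i)$ in $\h$.
It is a cone. The shapes $\kappa_\sigma$ of its generic pencil are also the
shapes of $\xi+z\,\phi\xi$ for a general point $(\xi,z)\in Z\times k$. By
Theorem~\ref{support-thm} and Lemma~\ref{subspaces-lem}, the parts of each
$\kappa_\sigma$ can be written as $a_s+b_s$ so that~\eqref{VZ} holds. Here we
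use the symmetry of that condition in $a$ and $b$. So
$R(\kappa_\sigma)\le R_i$ for all $\sigma$, and
Proposition~\ref{shape-prop} gives $\dim Z\le fR_i$. The center of $\h$ has
dimension $f$, which proves the first assertion.

The space $H^i(\Gamma_m,\F_p)$ is a direct summand of
$H^i(\Gamma_2,C^\infty(K/K_m,\F_p))$. The latter is the abutment of a
spectral sequence with the terms $H^j(K_m,\tH^l)$, where $j+l=i$. Since
$R_l\le R_i$ for $l\le i$, the second assertion follows from
Lemma~\ref{growth-lem}.
\end{proof}

\begin{ex}
Let $a=b=2$. In degree $2$, the partitions allowed by~\eqref{VZ} are $(4)$,
$(3,1)$, and $(2,2)$, with $R=1$, $5$, and $7$. In degree $3$, the partition
$(2,1,1)$ with $R=9$ is allowed as well. So the mod~$p$ cohomology in degrees
$2$ and $3$ grows at most like $p^{6fm}$ and $p^{8fm}$, while the index of
$\Gamma_m$ grows like $p^{15fm}$. The exponent $6$ is the one that
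Marshall~\cite{Mar2} predicted for the $L^2$-Betti numbers in degree $2$.
\end{ex}

\subsection{Ball quotients}
For lattices acting on the complex ball, the maximum $R_i$ has a closed
form.

\begin{cor}
Let $b=1$ and $0\le i<n-1$. Then $\dim\tH^i\le fni$ and
$$
 \dim_{\F_p}H^i(\Gamma_m,\F_p)\ll p^{mfni}.
$$
If the $i$-th Betti number of $\Gamma_m$ is at least $p^{m(fni-o(1))}$, then
$\dim\tH^i=fni$.
\end{cor}

\begin{proof}
For $b=1$, condition~\eqref{VZ} implies that the largest part of $\kappa$
satisfies $k_1\ge n-i\ge2$. Let $T'_e$ be the number of the other parts that
are equal to $e$. Then
$$
 2R(\kappa)=n^2-k_1^2+2+2T'_{k_1}+\sum\nolimits_e T'_e(T'_e+1-e^2).
$$
Since $k_1^2\ge4$, the last two terms add up to at most
$\sum_e T_e'^2\le(n-k_1)^2$. Hence $R(\kappa)\le n(n-k_1)+1\le ni+1$, with
equality for $\kappa=(n-i,1,\dotsc,1)$. So $R_i=ni+1$, and
Theorem~\ref{growth-thm} applies.

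The modules $\tH^l$ with $l<i$ have dimension at most $fn(i-1)$. If $\tH^i$
had dimension less than $fni$, the spectral sequence in the proof of
Theorem~\ref{growth-thm} would give
$\dim H^i(\Gamma_m,\F_p)\ll p^{m(fni-1)}$. This is incompatible with the
assumed growth of the Betti number.
\end{proof}

\begin{rem}
Lower bounds with this exponent were obtained for $n=3$ in~\cite{Mar1}. For
general $n$ and $i\not\equiv n$ modulo $2$, they were obtained in~\cite{DGG}
for certain lattices and split levels, conditionally on the endoscopic
classification. Wherever these bounds apply, the corollary determines the
dimension of the completed cohomology exactly. In those cases, the torsion
classes do not raise the growth exponent above that of the Betti numbers.
\end{rem}

\begin{rem}
The closest earlier work known to us is that of Pan~\cite{Pan2}, who bounds
the dimension of the completed cohomology of Hilbert modular varieties below
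the middle degree, and that of Lan and Pan~\cite{LP}, who restrict the
infinitesimal characters occurring outside the middle degree. Both papers
work with locally analytic vectors, so $p$ is inverted and the torsion is
not seen. In a local setting, Sorgdrager~\cite{Sor} bounds the dimension of
a Banach representation of $\mathrm{GL}_2$ having an infinitesimal character.
There too, an identity satisfied by the Lie algebra action limits the size
of the reduction modulo $p$. In our situation, no lift to characteristic
zero is available, and Proposition~\ref{acyclic-prop} takes its place.
\end{rem}

\bigskip
\end{document}
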